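\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\ccc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\sym}[3]{\left(\frac{#1}{#2}\right)_{#3}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

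\title{\sffamily\bfseries Serre's problem for toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the order of magnitude of the number of rational points of bounded height on a toric variety, outside an explicit thin set, at which given elements of the Brauer group of the torus vanish. The torus, the Brauer classes and the number field are arbitrary. This gives a positive answer to a question of Serre for all Brauer classes on projective space that ramify along linearly independent, possibly conjugate, hyperplanes.
\end{abstract}

\section{Introduction}
The solubility of a Diophantine equation can often be read off from a Brauer class. The oldest instance is the conic $sx^2+ty^2=z^2$, which has a rational point precisely when the quaternion algebra $(s,t)$ splits. Brauer--Severi varieties and cyclic norm equations behave in the same way. To count the soluble members of such a family is therefore to count the rational points of the base at which certain Brauer classes vanish.

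Let $X$ be a smooth projective variety over a number field $k$, let $U\subset X$ be a dense open subset, and let $\BB\subset\Br U$ be a finite subgroup. Put
\[
U(k)_\BB=\{t\in U(k): b(t)=0\text{ for all }b\in\BB\},\qquad \Delta=\sum_D\left(1-\frac{1}{|\partial_D\BB|}\right),
\]
where $\partial_D$ is the residue map at a prime divisor $D$ of $X$. For $X=\PP^n_\Q$ and $|\BB|=2$, Serre \cite{Serre} showed that $U(k)_\BB$ has $\ll B(\log B)^{-\Delta}$ points of anticanonical height at most $B$, and he asked whether this is sharp. His bound was generalised by Loughran and Smeets \cite{LS}. For bases of Picard rank $\rho$, Loughran \cite{Lou} conjectured the order of growth
\begin{equation}\label{eConj}
B(\log B)^{\rho-1-\Delta}.
\end{equation}
He proved this, with an asymptotic formula, when $X$ is toric and $U$ is its torus, under two restrictions: the torus is anisotropic, and the classes are algebraic, that is, trivial over $\overline k$. In \cite[Section 1.1]{Lou} he leaves the removal of each restriction as a problem calling for new methods. We remove both, as far as the order of magnitude is concerned. The answer is not always \eqref{eConj}.

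Let $T$ be a non-trivial torus over $k$, let $X$ be a smooth projective equivariant compactification of $T$, and let $\BB\subset\Br T$ be a finite subgroup. Let $D_j$, $j\in J$, be the irreducible components over $k$ of $X\setminus T$. Write $\partial_j$ for the residue map at $D_j$, and put
\[
d_j=|\partial_j\BB|,\qquad \Delta_j=1-1/d_j.
\]
Let $K_j$ be the field of constants of $D_j$. A dense open subset $O_j$ of $D_j$ is a quotient torus of $T_{K_j}$, and $\partial_j\BB\subset H^1(O_j,\Q/\Z)$. We can thus evaluate a residue $c$ at the image of $t\in T(k)$ in $O_j(K_j)$, obtaining $c(t)\in H^1(K_j,\Q/\Z)$. Our exceptional set is
\begin{equation}\label{eOmega}
\Omega=\{t\in T(k): c(t)=0\text{ for some }j\in J\text{ and some non-zero }c\in\partial_j\BB\}.
\end{equation}

Let $H$ be a height function attached to a big line bundle $L$ on $X$. For $u$ in the dual of $\operatorname{Pic}(X)_\R$, write $u_j=D_j\cdot u$. The dual of the effective cone is the cone $C$ on which all $u_j\geq0$. Let $\theta$ be the maximum of $\sum_ju_j$ on $\{u\in C: L\cdot u=1\}$, and let $P$ be the polytope on which it is attained. For a non-empty face $F$ of $P$, possibly $P$ itself, let $J(F)$ be the set of $j$ for which $u_j$ is not identically zero on $F$, and put
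\[
a(F)=\dim F-\sum_{j\in J(F)}\Delta_j,\qquad a=\max_F a(F).
\]
Finally, let $\nu$ be the greatest length of a chain of faces $F_0\subsetneq\dots\subsetneq F_\nu$ with $a(F_i)=a$ for all $i$.

\begin{theorem}\label{tMain}
The set $\Omega$ is thin. If $T(k)_\BB$ is non-empty, then for all sufficiently large $B$ we have
\[
N(B):=\#\{t\in T(k)_\BB\setminus\Omega: H(t)\leq B\}\asymp B^{\theta}(\log B)^{a}(\log\log B)^{\nu}.
\]
The implied constants depend only on $X$, $\BB$ and $H$.
\end{theorem}

We do not prove an asymptotic formula. The next theorem says exactly when the order \eqref{eConj} is correct.

\begin{theorem}\label{tAnti}
Suppose that $H$ is anticanonical and that $T(k)_\BB$ is non-empty. Then $N(B)\gg B(\log B)^{\rho-1-\Delta}$. The matching upper bound holds if and only if $a(F)<a(P)$ for every proper face $F$ of $P$, and this is the case whenever $T$ is anisotropic. If all classes in $\BB$ are algebraic, then $\Omega$ is empty.
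\end{theorem}

For transcendental classes, the closest earlier results concern split tori over $\Q$. Diagonal conics were treated by Hooley \cite{Hooley}, Guo \cite{Guo}, and Loughran, Rome and Sofos \cite{LRS}. Chan, Koymans and Rome \cite{CKR} extended this to finitely many quaternion algebras with monomial entries on $\PP^n_\Q$. For a family over $\PP^1\times\PP^1$, Browning, Lyczak and Sarapin \cite{BLS} found that a thin set dominates the count. Wilson \cite{Wilson} removed this set and found a factor $\log\log B$, as had been seen in a product example in \cite{LRS}. He points out that a geometric interpretation of this factor is missing, and Theorem~\ref{tMain} supplies one. The asymptotic formulae in \cite{CKR, LRS, Wilson} are more precise than our result in the cases that they cover. More recently, Mitankin, Sch\"afer, Schindler and Wilsch \cite{MSSW} studied local solubility in certain families over split toric varieties, where a convergence condition also plays a role. In another direction, Sofos \cite{Sofos} solved Serre's problem for sums of quaternion symbols in sufficiently many variables.

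In Serre's own setting no exceptional set is needed.

\begin{theorem}\label{tSerre}
Let $U\subset\PP^n_k$ be the complement of a Galois-stable union of at most $n+1$ linearly independent hyperplanes of $\PP^n_{\overline k}$. Let $\BB\subset\Br U$ be a finite subgroup with $U(k)_\BB\neq\varnothing$, and let $H$ be an anticanonical height. Then for all sufficiently large $B$ we have
\[
\#\{t\in U(k)_\BB: H(t)\leq B\}\asymp\frac{B}{(\log B)^{\Delta}}.
\]
\end{theorem}

For example, if $E/k$ is a cubic extension, then the conic $\mathrm{Tr}_{E/k}(tx^2)=0$ is soluble for $\asymp B(\log B)^{-1/2}$ points $t\in\PP(E)$ of anticanonical height at most $B$.

The upper bound in Theorem~\ref{tMain} comes from a sieve that acts at several scales. For the lower bound, we parametrise points by elements $\alpha$ of an \'etale algebra. The local invariant at a prime dividing $\alpha$ is then a power residue symbol in the conjugates of $\alpha$. We organise the resulting character sum by linked indices, as in Heath-Brown \cite{HB}, Fouvry and Kl\"uners \cite{FK}, and \cite{CKR}. Its bilinear part is estimated by the method used for spin symbols by Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR} and by Koymans and Milovic \cite{KM}. Global reciprocity disposes of the terms in which a variable is paired with its own conjugates, so no short character sums occur.

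\section{Prerequisites}
In this section we define our residue symbols, parametrise the rational points of $T$, and reduce Theorem~\ref{tMain} to two estimates. We abbreviate $H^1(V,\Q/\Z)$ to $H^1(V)$, and $\Nm$ denotes the absolute norm. For standard facts on Brauer groups we refer to \cite{CTS}.

\subsection{Cyclic covers of tori}
\begin{lemma}\label{lCover}
Let $Q$ be a torus over a number field $K$. Let $c\in H^1(Q)$, and put $c^0=c-c(1)$.
\begin{enumerate}
\item[(i)] We have $c^0=0$ if and only if $c$ vanishes over $\overline K$.
\item[(ii)] We have $c^0(st)=c^0(s)+c^0(t)$ in $H^1(Q\times Q)$.
\item[(iii)] For all but finitely many primes $\pp$ of $K$, the map $t\mapsto\exp(2\pi i\,c^0(t)(\Frob_\pp))$ is a character of $Q(\FF_\pp)$, which is non-trivial if $c^0\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V$ is geometrically connected, then the kernel of $H^1(V)\to H^1(V_{\overline K})$ consists of the constant classes. This gives (i). The difference of the two sides of (ii) vanishes over $\overline K$ by the K\"unneth formula, and it vanishes at the identity, so it is zero. Spreading out (ii) gives the first part of (iii).

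If $c^0$ has order $d>1$, then by (i) it defines a geometrically integral cover of degree $d$. By the Lang--Weil estimate, this cover has $(1+o(1))|Q(\FF_\pp)|$ points over $\FF_\pp$. It would have $d|Q(\FF_\pp)|$ points if the character were trivial.
\end{proof}

\subsection{Residue symbols and reciprocity}\label{sSymbols}
Let $E=\prod_{j\in J}K_j$ be any product of finite extensions of $k$, and put $n_j=[K_j:\Q]$. Let $R_j=\mathrm{Res}_{K_j/k}\Gm$ and $R=\prod_jR_j$, so that $R(k)=E^\times$. We regard $K_j^\times$ as a subgroup of $E^\times$, and we write $\alpha_j$ for the components of $\alpha\in E^\times$. Over $\overline k$, the torus $R$ has one coordinate $y_e$ for each $k$-algebra homomorphism $e:E\to\overline k$.

Writing $E\otimes_kK_j=K_j\times E_j$, we obtain $R_{K_j}=\Gm\times Q_j$ with $Q_j=\mathrm{Res}_{E_j/K_j}\Gm$. Let $y$ be the coordinate on $\Gm$. By the Gysin sequence and the equality $\Br(\mathbb A^1\times Q_j)=\Br Q_j$, each $b\in\Br R$ satisfies
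\begin{equation}\label{eDecomp}
b_{K_j}=y\cup\partial_jb+b',\qquad \partial_jb\in H^1(Q_j),\quad b'\in\Br Q_j.
\end{equation}
Up to sign, $\partial_jb$ is the residue along $y=0$. Given a finite subgroup $\BB\subset\Br R$, we define $d_j$, $\Delta_j$ and $\Omega\subset R(k)$ as in the introduction, with $Q_j$ in place of $O_j$.

We say that $b$ \emph{joins} $j$ to $l$ if the pullback of $(\partial_jb)^0$ along $(R_l)_{K_j}\to Q_j$ is non-zero. Here $l=j$ is allowed. The classes that do not join $j$ to $l$ form a subgroup. By Lemma~\ref{lCover}(ii), the residue $\partial_jb$ is constant if and only if $b$ joins $j$ to nothing.

This relation is symmetric in $j$ and $l$. Indeed, iterating \eqref{eDecomp} over $\overline k$ expresses $b_{\overline k}$ as a sum of symbols in pairs of coordinates $y_e,y_{e'}$. The coefficients form an alternating matrix, whose row $e$ describes the residue along $y_e=0$. The set of non-zero entries is Galois-stable. So $b$ joins $j$ to $l$ exactly when the $(j,l)$ block of this matrix is non-zero.

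Fix a finite subgroup $\BB\subset\Br R$. Let $S$ be a finite set of places of $k$ that contains the infinite places, the places dividing $|\BB|$, and the places ramified in $E$. We take $S$ so large that
\begin{itemize}
\item each ring $\OO_{K_j,S}$ of $S$-integers is a principal ideal domain;
\item all $b\in\BB$, and the corresponding classes in \eqref{eDecomp}, extend over the $S$-integers;
\item Lemma~\ref{lCover}(iii) holds outside $S$ for each $\partial_jb$ and for its pullback to each $R_l$.
\end{itemize}
Unless we say otherwise, ideals are ideals of finite index in $\OO_{E,S}=\prod_j\OO_{K_j,S}$. We call $\aaa$ \emph{simple} if $N_{E/k}\aaa$ is squarefree.

Let $\pp$ be a simple prime of $K_j$, lying over $v$. Then $K_{j,\pp}=k_v$ and $Q_j(\FF_\pp)=(\OO_{E,S}/v\pp^{-1})^\times$. Let $\psi_{b,\pp}$ be the character of this group attached to $(\partial_jb)^0$ by Lemma~\ref{lCover}. For $\alpha$ coprime to $v\pp^{-1}$ we put
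\[
\sym{\alpha}{\pp}{b}=\exp\big(2\pi i\,(\partial_jb)(1)(\Frob_\pp)\big)\,\psi_{b,\pp}(\alpha).
\]
We extend this symbol and $\psi_{b,\pp}$ multiplicatively from $\pp$ to simple ideals $\aaa$. Both are characters in the variable $b$, and
\[
\sym{\alpha\beta}{\aaa}{b}=\sym{\alpha}{\aaa}{b}\psi_{b,\aaa}(\beta).
\]

\begin{lemma}\label{lSymbol}
Let $b\in\BB$ and $v\notin S$, and let $\pp$ be a simple prime of $K_j$ over $v$.
\begin{enumerate}
\item[(i)] If $\alpha$ is a unit at $v$, then $\inv_vb(\alpha)=0$. If $\alpha$ generates $\pp$ in $\OO_E\otimes_{\OO_k}\OO_v$, then
\[
\exp(2\pi i\inv_vb(\alpha))=\sym{\alpha}{\pp}{b}.
\]
\item[(ii)] The character $\psi_{b,\pp}$ is non-trivial on $(\OO_{K_l,S}/v)^\times$ if and only if $b$ joins $j$ to $l$.
\item[(iii)] If $(\alpha)$ is simple and $b(\alpha)$ has trivial invariant at every place of $S$, then $\sym{\alpha}{(\alpha)}{b}=1$.
\end{enumerate}
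\end{lemma}

\begin{proof}
The first claim in (i) holds since $\Br\OO_v=0$. For the second, evaluate \eqref{eDecomp} over $K_{j,\pp}$. The coordinate $y$ of $\alpha$ is a uniformiser, and its coordinate in $Q_j$ is integral. So $b'$ contributes nothing, while the cup product has invariant $(\partial_jb)(\alpha)(\Frob_\pp)$; this fixes our sign convention. Part (ii) is Lemma~\ref{lCover}(iii). Part (iii) follows from (i), since the local invariants of $b(\alpha)$ sum to zero.
\end{proof}

\subsection{Prime elements}
Let $k_S=\prod_{v\in S}k_v$. For $w\in\R$, let $r_j(w)\in R_j(k_S)$ be equal to $\exp(w/n_j)$ at each infinite place of $K_j$ and to $1$ at each finite place. For $u\in\R^J$, put $r(u)=(r_j(u_j))_j$. We also regard $r(u)$ as an idele.

Every ideal class of $K_j$ contains an integral ideal supported on $S$. By the unit theorem, we can therefore choose for each ideal $\aaa$ of $\OO_{K_j,S}$ a generator
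\begin{equation}\label{eGenerator}
\gamma(\aaa)\in\OO_{K_j}\cap r_j(\log\Nm\aaa)\,\mathcal C_j,
\end{equation}
where $\mathcal C_j\subset R_j(k_S)$ is a fixed compact set.

We use the Siegel--Walfisz theorem for Hecke characters, due to Mitsui \cite{Mitsui}; see also \cite{Kai}. Let $\omega$ be a unitary Hecke character of a fixed number field, not of the form $\Nm^{it}$. If the norm of its conductor and its archimedean parameters are at most $(\log Y)^A$, then
\begin{equation}\label{eMitsui}
\sum_{\Nm\pp\leq Y}\omega(\pp)\ll_AY(\log Y)^{-A}.
\end{equation}
The form that we need is the following. A smooth function on $R_j(k_S)$ is understood to be locally constant at the finite places.

\begin{lemma}\label{lPrimes}
Fix $A>0$, a compact set $\mathcal C\subset R_j(k_S)$, and a smooth compactly supported function $\Phi$ on $R_j(k_S)$. Let $Y$ be large, let $g\in r_j(\log Y)\mathcal C$, and let $\varpi$ run over the prime elements of $\OO_{K_j,S}$.
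\begin{enumerate}
\item[(i)] If $\xi$ is a non-principal character of $(\OO_{K_j,S}/\qq)^\times$ and $\Nm\qq\leq(\log Y)^A$, then, uniformly in $Y'$,
\[
\sum_{\Nm(\varpi)>Y'}\Phi(\varpi/g)\xi(\varpi)\ll Y(\log Y)^{-A}.
\]
\item[(ii)] If $\Phi$ is non-negative and non-zero, then $\sum_\varpi\Phi(\varpi/g)\gg Y/\log Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only prime ideals of norm $\asymp Y$ occur. Apply Poisson summation to the sum over the generators $\varpi$ of one such ideal $\pp$. We get an integral of $\widehat\Phi(\omega)\omega(\varpi/g)\xi(\varpi)$ over the characters $\omega$ of $R_j(k_S)$ for which $\omega\xi$ is trivial on $\OO_{K_j,S}^\times$. For each of these, $\pp\mapsto\omega(\varpi)\xi(\varpi)$ is a Hecke character. The characters $\omega$ form countably many lines $\{\omega_0|\cdot|_S^{it}:t\in\R\}$. The transform $\widehat\Phi$ is supported on characters of bounded conductor, and it decays rapidly in the archimedean parameters. So we may assume that these parameters are at most $\log Y$, and $\widehat\Phi$ is integrable uniformly in $\xi$.

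In (i), every Hecke character that occurs is ramified at a prime dividing $\qq$, and \eqref{eMitsui} gives the bound. In (ii), the same argument applies to all lines except the one through the trivial character. That line contributes $\sum_\pp\Phi^*(\Nm\pp/|g|_S)$, where $\Phi^*$ is a positive multiple of the integral of $\Phi$ along the fibres of $|\cdot|_S$. The prime ideal theorem finishes the proof.
\end{proof}

\subsection{Heights}\label{sHeights}
We return to the toric variety $X$. The facts on fans and heights used here can be found in \cite{BT95, BT98}.

Let $\Lambda$ be the cocharacter lattice of $T_{\overline k}$. The primitive generators of the rays of the fan fall into Galois orbits indexed by $J$, and $K_j$ is the field of definition of a member $e_j$ of the $j$-th orbit. We may therefore identify these generators with the homomorphisms $e:E\to\overline k$, where $E=\prod_jK_j$. The map $\pi=\prod_ee\circ y_e$ is a homomorphism $R\to T$ over $k$. It is surjective on cocharacters, because the fan is smooth and complete.

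We have $O_j=T_{K_j}/e_j(\Gm)$. The map $\pi$ extends to a smooth morphism $\mathbb A^1\times Q_j\to T_{K_j}\cup O_j$, under which $O_j$ pulls back to the divisor $y=0$. The induced map $Q_j\to O_j$ is surjective with connected kernel, so it is injective on $H^1$. Hence, for any $\tau\in T(k)$, the pullback of $\BB$ along $\alpha\mapsto\tau\pi(\alpha)$ has the same numbers $d_j$ as $\BB$, and its exceptional set is the preimage of $\Omega$.

A non-zero $c\in\partial_j\BB$ pulls back to a connected cover of $T_{K_j}$ of degree greater than one. If $c(t)=0$, then $t$ lifts to a $K_j$-point of this cover. So $\Omega$ is thin by \cite[Proposition 3.2.1]{Topics}. The same argument applies on $R$.

Let $\overline e_j\in\Lambda_\R$ be the average of the $j$-th orbit. Then
\[
C=\Big\{u\in\R_{\geq0}^J:\sum_ju_j\overline e_j=0\Big\}.
\]
Since the fan is complete, every Galois-invariant vector in $\Lambda_\R$ is a non-negative combination of the $\overline e_j$. In particular, $C$ contains a vector with all coordinates positive. At each infinite place, $\pi(r(u))$ is the exponential of $[k:\Q]^{-1}\sum_ju_j\overline e_j$, so
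\begin{equation}\label{eScaling}
\pi(r(u))=1\qquad\text{for }u\in C.
\end{equation}

For each place $v$, extend the normalised absolute value to $\overline k_v$ and fix an embedding $\overline k\subset\overline k_v$. Define $\ell_v:T(k_v)\to\Lambda_\R$ by $\langle\chi,\ell_v(t)\rangle=-\log|\chi(t)|_v$ for all characters $\chi$. This is a proper homomorphism, and its image is fixed by the decomposition group. For almost all $v$, its kernel is $T(\OO_v)$ and its image lies in $(\log\Nm v)\Lambda$.

Write $L=\sum_j\lambda_jD_j$ in $\operatorname{Pic}(X)_\Q$. Let $\varphi$ be the function on $\Lambda_\R$ that is linear on each cone and equal to $\lambda_j$ on the $j$-th orbit. Then
\begin{equation}\label{eHeight}
\log H(t)=\sum_v\varphi(\ell_v(t))+O(1).
\end{equation}
As $\varphi$ is Lipschitz, translation by a fixed element of $T(k)$ changes $H$ by a bounded factor.

The next lemma is a coarse form of the parametrisation by universal torsors; compare \cite{Salberger}.

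\begin{lemma}\label{lParam}
There is a finite set $T_0\subset T(k)$ with the following property. For every $t\in T(k)$ there are $\tau\in T_0$, $\alpha\in\OO_E\cap E^\times$ and $u\in C$ such that $t=\tau\pi(\alpha)$ and $L\cdot u=\log H(t)+O(1)$, and such that, for each $j$, we have $u_j\geq1$ and all conjugates of $\alpha_j$ have absolute value at most $\exp(u_j/n_j)$.
\end{lemma}

\begin{proof}
For each $v$, write $\ell_v(t)=\sum_el_ee$, where $l_e\geq0$ and the $e$ with $l_e>0$ span a cone of the fan. This expression is unique, so $l_e$ is constant on the orbits of the decomposition group. These orbits correspond to the places of $E$ over $v$. We can thus choose $z_v\in R(k_v)$ with
\[
0\leq-\log|y_e(z_v)|_v=l_e+O(1)\qquad\text{for all }e.
\]
Outside a fixed finite set of places the error term can be taken to be zero, since $l_e\in\Z\log\Nm v$ by smoothness of the fan. Then $z=(z_v)$ is an idele of $E$, and $t\pi(z)^{-1}$ lies in a fixed compact set of adelic points of $T$.

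Let $h_j\geq0$ be minus the logarithm of the idele norm of the $j$-th component of $z$. By \eqref{eHeight}, we have $\sum_j\lambda_jh_j=\log H(t)+O(1)$. The product formula for the characters of $T$ defined over $k$ gives $\sum_jh_j\overline e_j=O(1)$. Adding a bounded non-negative vector to $h$, we find $u\in C$ with $u=h+O(1)$.

Each component of $zr(u)$ has idele norm $\asymp1$. Hence $zr(u)=\alpha\kappa$, with $\alpha\in E^\times$ and $\kappa$ in a fixed compact set. By \eqref{eScaling}, the rational point $t\pi(\alpha)^{-1}=t\pi(z)^{-1}\pi(\kappa)$ lies in a fixed compact set, and so in a fixed finite set. Since $z$ has absolute value at most $1$ everywhere, $\alpha$ has bounded denominator and the conjugates of $\alpha_j$ are $O(\exp(u_j/n_j))$. It remains to multiply $\alpha$ by a fixed integer and to add a fixed element of $C$ to $u$.
\end{proof}

\subsection{An integral}
Put $w(u)=\prod_j(1+u_j)^{-\Delta_j}$. We give a dilate $sF$ of a face of $P$ its Lebesgue measure of dimension $\dim F$, a point having measure one.

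\begin{lemma}\label{lIntegral}
For $s\geq3$ we have $\int_{sP}w(u)\,du\ll s^a(\log s)^\nu$. Moreover, there is a face $F$ such that, for large $s$, the integral of $w$ over
\[
\{u\in sF: u_j\geq s^{3/5}\text{ for all }j\in J(F)\}
\]
is $\gg s^a(\log s)^\nu$.
\end{lemma}

\begin{proof}
Let $F$ be any face, and put $f=\dim F$. The simplices in its barycentric subdivision correspond to the flags $F_0\subset\dots\subset F_f=F$ with $\dim F_i=i$. Fix a flag, let $p_i$ be the barycentre of $F_i$, and put $a_i=a(F_i)$. The dilated simplex consists of the points
\[
u=\sum_{i=0}^f(z_i-z_{i+1})p_i,\qquad s=z_0\geq z_1\geq\dots\geq z_f\geq z_{f+1}=0.
\]
If $i$ is the least index with $j\in J(F_i)$, then $u_j\asymp z_i$. So the integral of $w$ over the simplex has the same order as
\[
(1+s)^{a_0}\int\prod_{i=1}^f(1+z_i)^{a_i-a_{i-1}-1}\,dz_1\cdots dz_f.
\]
Substitute $g_i=\log(1+z_i)-\log(1+z_{i+1})$ and put $G=\log(1+s)$. This turns the last expression into the integral of $\exp(\sum_ia_ig_i)$ over the set where $g_i\geq0$ and $\sum_ig_i=G$. If the largest $a_i$ equals $a'$ and occurs $\mu$ times, then this integral is $\asymp\exp(a'G)G^{\mu-1}$. The upper bound follows.

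For the lower bound, take a chain of $\nu+1$ faces on which the maximum $a$ is attained. Let $F$ be its largest member, and refine the chain to a flag. Since $a_f=a$, the condition $g_f\geq2G/3$ does not affect the order of the integral. It implies $u_j\gg s^{2/3}$ for all $j\in J(F)$.
\end{proof}

\subsection{Reduction to two estimates}
In the following two propositions, $E$, $R$, $\BB\subset\Br R$ and $S$ are as in Section~\ref{sSymbols}. They are proved in Sections~\ref{sUpper} and~\ref{sLower} respectively.

\begin{proposition}\label{pUpper}
Let $x_j\geq2$ for $j\in J$. The number of integral $\alpha\in R(k)_\BB\setminus\Omega$ such that all conjugates of each $\alpha_j$ have absolute value at most $x_j^{1/n_j}$ is $\ll\prod_jx_j(\log x_j)^{-\Delta_j}$.
\end{proposition}

\begin{proposition}\label{pLower}
Suppose that $1\in R(k)_\BB$, and fix a neighbourhood $\UU$ of $1$ in $R(k_S)$. Let $u\in\R^J$, and put $x_j=\exp(u_j)$ and $x=\prod_jx_j$. Suppose that $x$ is large and that $\log x_j\geq(\log x)^{1/2}$ for all $j$. Then the number of $\alpha\in R(k)_\BB\cap\OO_{E,S}\cap r(u)\UU$ with $(\alpha)$ simple is $\gg\prod_jx_j(\log x_j)^{-\Delta_j}$.
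\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{tMain}]
We saw in Section~\ref{sHeights} that $\Omega$ is thin. We now prove the upper bound. The conclusion of Lemma~\ref{lParam} remains true if a bounded element of $C$ is added to $u$, so each $t$ is accounted for by a set of $u$ of volume $\gg1$. Applying Proposition~\ref{pUpper} for each $\tau\in T_0$, we get
\[
N(B)\ll\int_{\substack{u\in C\\ L\cdot u\leq\log B+O(1)}}\exp\Big(\sum_ju_j\Big)w(u)\,du.
\]
For integers $s,q\geq0$, consider the part of $C$ on which $L\cdot u\in[s,s+1]$ and $\theta L\cdot u-\sum_ju_j\in[q,q+1]$. Write $u$ as a non-negative combination of the vertices of $\{u\in C:L\cdot u=1\}$. The vertices outside $P$ have coefficients $O(q+1)$, so $u$ is within $O(q+1)$ of $(s+3)P$. Moving this far changes $w$ by a factor of at most $(q+2)^{O(1)}$. This part therefore contributes
\[
\ll\exp(\theta s-q)(q+2)^{O(1)}\int_{(s+3)P}w(u)\,du.
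\]
Lemma~\ref{lIntegral} and summation over $q$ and $s$ give the upper bound.

For the lower bound, we translate so that $1\in T(k)_\BB$. Apply Proposition~\ref{pLower} to $\pi^*\BB$, with $\UU$ small and $x_j=Y^{n_j}$. This gives $\gg x(\log x)^{-|J|}$ points of the zero locus that are integral and have conjugates $O(Y)$. By Cohen's theorem \cite[Section 13.1]{MW}, a thin set contains only $O(x^{1-\delta})$ such points, for some $\delta>0$. Hence $T(k)_\BB\setminus\Omega$ is non-empty. After a second translation we may assume that it contains $1$.

For each $j$ and each non-zero $c\in\partial_j\BB$, the class $c(1)$ is now non-zero at some finite place of $K_j$. We include the places below these in $S$. Evaluation of $c$ at local points is locally constant, so for small $\UU$ no $\alpha\in r(u)\UU$ has $\pi(\alpha)\in\Omega$.

Let $F$ be the face given by Lemma~\ref{lIntegral}, and restrict $\pi^*\BB$ to the subtorus $\prod_{j\in J(F)}R_j$. By \eqref{eDecomp}, the residues of the restricted classes are the restrictions of the residues. Since evaluation at $1$ is injective on $\partial_j\BB$, the numbers $d_j$ do not change for $j\in J(F)$. Let $s=\log B-c_0$ with $c_0$ a large constant, and let $u\in sF$ satisfy $u_j\geq s^{3/5}$ for all $j\in J(F)$. Then $\sum_ju_j=\theta s$, and Proposition~\ref{pLower} for the subtorus produces $\gg B^\theta w(u)$ elements $\alpha$.

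Let $t=\pi(\alpha)$ for one of them. By \eqref{eScaling}, the vectors $\ell_v(t)$ are bounded for $v\in S$. For $v\notin S$, either $\ell_v(t)=0$, or $\ell_v(t)=(\log\Nm v)e$, where $e$ corresponds to the unique prime over $v$ dividing $\alpha$. Thus \eqref{eHeight} gives $\log H(t)=L\cdot u+O(1)\leq\log B$. Moreover, $t$ determines the ideal $(\alpha)$. It therefore determines $u$ up to a bounded error, and $\alpha$ up to $O(1)$ choices. Integrating over $u$ and using Lemma~\ref{lIntegral}, we obtain the lower bound.
\end{proof}

\section{Sieve weights}\label{sUpper}
In this section we prove Proposition~\ref{pUpper}. The condition at a prime dividing one of the $\alpha_j$ involves the others, and these may be far too small to be equidistributed modulo that prime. We therefore sieve each range of primes with the smaller variables held fixed.

Write $J=\{1,\dots,m\}$. We may assume that $x_0\leq x_1\leq\dots\leq x_m$, where $x_0$ is a large constant exceeding the residue characteristics of $S$. Let $\mathcal A$ be the set to be counted, which we assume to be non-empty. Let $\mathcal A_i$ be the set of initial segments $(\alpha_1,\dots,\alpha_i)$ of its elements; $\mathcal A_0$ has one element. We write $\EE_i$ for the average over $(\alpha_i,\dots,\alpha_m)\in\prod_{j\geq i}\OO_{K_j}\otimes\widehat\Z$ with respect to Haar measure.

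Call $\alpha$ \emph{bad} at a rational prime $p>x_0$ if it generates a prime ideal $\pp$ of norm $p$ in $\OO_E\otimes\Z_p$, and $\sym{\alpha}{\pp}{b}\neq1$ for some $b\in\BB$. This depends only on $\alpha$ modulo $p^2$. By Lemma~\ref{lSymbol}(i), no element of $\mathcal A$ is bad at any $p$.

\begin{lemma}\label{lDensity}
Fix $(\alpha_1,\dots,\alpha_{i-1})\in\mathcal A_{i-1}$. For $p>x_{i-1}$, let $g(p)$ be the probability under $\EE_i$ that $\alpha$ is bad at $p$. Then $g(p)\ll1/p$, and for $z\geq x_{i-1}$ we have
\[
\prod_{x_{i-1}<p<z}(1-g(p))\ll\left(\frac{\log x_{i-1}}{\log z}\right)^{\Delta_i+\dots+\Delta_m}.
\]
The implied constants do not depend on the fixed segment.
\end{lemma}

\begin{proof}
Put $\alpha'=(\alpha_1,\dots,\alpha_{i-1},1,\dots,1)$. This is a unit at $p$, since its components have non-zero norms of absolute value at most $x_{i-1}$. Let $\pp$ be a prime of norm $p$ in $K_j$, where $j\geq i$, and let $v$ be the place below it. The probability that $\alpha$ generates $\pp$ in $\OO_E\otimes\Z_p$ is $1/p+O(1/p^2)$. Given this event, $(\alpha_i,\dots,\alpha_m)$ is uniformly distributed among the units modulo $v\pp^{-1}$.

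Let $\Gamma_j$ be the group of residues $\partial_jb$ of those $b\in\BB$ that join $j$ to no $l\geq i$. For $c\in\Gamma_j$, let $\xi_c$ be the ray class character of $K_j$ corresponding to $c(\alpha')$. By orthogonality and Lemma~\ref{lSymbol}(ii), the conditional probability that all symbols at $\pp$ are trivial is $d_j^{-1}\sum_{c\in\Gamma_j}\xi_c(\pp)$. Hence
\begin{equation}\label{eDensity}
g(p)=\frac1p\sum_{j\geq i}\ \sum_{\substack{\pp\subset\OO_{K_j}\\ \Nm\pp=p}}\Big(\Delta_j-\frac1{d_j}\sum_{0\neq c\in\Gamma_j}\xi_c(\pp)\Big)+O(p^{-2}).
\end{equation}

Let $0\neq c\in\Gamma_j$. If $\alpha\in\mathcal A$ extends our segment, then $c(\alpha')=c(\alpha)$ by Lemma~\ref{lCover}(ii). Since $\alpha\notin\Omega$, the character $\xi_c$ is non-trivial. Its order divides $|\BB|$, and it is unramified away from $S$ and $N_{E/k}\alpha'$. So its conductor has norm at most $x_{i-1}^{O(1)}$. The Hadamard factorisation of the entire function $L(s,\xi_c)$ then gives
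\[
-\operatorname{Re}\frac{L'}{L}(\sigma,\xi_c)\leq O(\log x_{i-1})\qquad(1<\sigma\leq2),
\]
because the zeros contribute with a favourable sign. For $y\geq x_0$, the sum of $\xi_c(\pp)/\Nm\pp$ over $\Nm\pp<y$ equals $\log L(1+1/\log y,\xi_c)+O(1)$. It follows that
\[
\operatorname{Re}\sum_{x_{i-1}<\Nm\pp<z}\frac{\xi_c(\pp)}{\Nm\pp}=-\int_{1+1/\log z}^{1+1/\log x_{i-1}}\operatorname{Re}\frac{L'}{L}(\sigma,\xi_c)\,d\sigma+O(1)\leq O(1).
\]
This one-sided bound, together with \eqref{eDensity} and Mertens' theorem for $K_j$, proves the lemma.
\end{proof}

Let $n=\max_jn_j$ and $\eta=1/(6mn)$. Taking $x_0$ large, we have $g(p)\leq1/2$ and $g(p)\ll1/p$, so our sieve problems have bounded dimension. For each $i$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides upper bound weights $\mu^+_{i,d}$ with $|\mu^+_{i,d}|\leq1$. They are supported on squarefree $d<x_i^\eta$ composed of primes exceeding $x_{i-1}$, and they depend on $g$ only through the bound on its dimension. The function
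\[
W_i(\alpha)=\sum_d\mu^+_{i,d}\,\mathbf 1(\alpha\text{ is bad at every }p\mid d)
\]
is non-negative and equals $1$ on $\mathcal A$. Moreover, $\sum_d\mu^+_{i,d}g(d)\ll\prod_{x_{i-1}<p<x_i^\eta}(1-g(p))$. So Lemma~\ref{lDensity} gives, uniformly on $\mathcal A_{i-1}$,
\begin{equation}\label{eWeight}
\EE_iW_i\ll V_i:=\left(\frac{\log x_{i-1}}{\log x_i}\right)^{\Delta_i+\dots+\Delta_m}.
\end{equation}
If $x_i^\eta\leq x_{i-1}$, we take $W_i=1$. Then \eqref{eWeight} still holds, since $V_i\asymp1$.

Define
\[
\Sigma_i=\sum_{(\alpha_1,\dots,\alpha_i)\in\mathcal A_i}\EE_{i+1}(W_1\cdots W_i),
\]
so that $\Sigma_0=1$ and $\Sigma_m=|\mathcal A|$. Fix a segment in $\mathcal A_{i-1}$. By positivity, we may extend the sum over $\alpha_i$ to a cube of side $\asymp x_i^{1/n_i}$ with respect to an integral basis. On expanding the weights, the summand becomes a sum of at most $x_i^{m\eta}$ functions of $\alpha_i$. Each is bounded by $1$ and has period at most $x_i^{2m\eta}$. The sum over the cube is therefore
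\[
\ll x_i\,\EE_i(W_1\cdots W_i)+x_i^{1-1/n_i+3m\eta}.
\]
The weight $W_i$ involves only primes greater than $x_{i-1}$, and the earlier weights involve only smaller primes. By the Chinese remainder theorem, $\EE_i(W_1\cdots W_i)=\EE_i(W_1\cdots W_{i-1})\,\EE_iW_i$. Using \eqref{eWeight} and summing over $\mathcal A_{i-1}$, we obtain
\[
\Sigma_i\ll x_iV_i\,\Sigma_{i-1}+x_1\cdots x_i\cdot x_i^{-1/(2n)}.
\]
Since $V_1\cdots V_i\gg(\log x_i)^{-m}$, induction gives $\Sigma_i\ll\prod_{l\leq i}x_lV_l$. Finally, $V_1\cdots V_m\asymp\prod_j(\log x_j)^{-\Delta_j}$. This proves Proposition~\ref{pUpper}.

\section{Character sums}\label{sLower}
We now prove Proposition~\ref{pLower}. Let $\BB_j$ be the group of $b\in\BB$ for which $\partial_jb$ is constant. These constants cut out an abelian extension $M_j/K_j$, unramified outside $S$. With $g_j=[\BB:\BB_j]$, we have
\[
d_j=g_j[M_j:K_j].
\]

Local invariants are locally constant and vanish at $1$. After shrinking $\UU$, we may therefore assume that $\UU=\prod_j\UU_j$ is relatively compact, and that for every $u'\in\R^J$ the following hold:
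\begin{itemize}
\item $\inv_vb$ vanishes on $r(u')\UU$ for all $v\in S$ and $b\in\BB$;
\item each element of $r_j(u_j')\UU_j$ is a local norm from $M_j$ at all places over $S$.
\end{itemize}
By the second property and Artin reciprocity, the ideal $(\alpha_j)$ has trivial Artin symbol in $M_j$ whenever $\alpha\in r(u)\UU$.

Choose smooth functions $\Phi_j\geq0$ with compact support in $\UU_j$ and $\Phi_j(1)>0$, and put $\Phi=\prod_j\Phi_j$. It suffices to bound from below the sum
\[
\mathcal N=\sum_{\substack{\alpha\in R(k)_\BB\cap\OO_{E,S}\\(\alpha)\text{ simple}}}\Phi(\alpha/r(u)).
\]
Note that $\Nm(\alpha_j)\asymp x_j$ for every term.

\subsection{Linked indices}
Let $(\alpha)$ be simple, with $\alpha\in r(u)\UU$. By the Albert--Brauer--Hasse--Noether theorem and Lemma~\ref{lSymbol}(i), we have $\alpha\in R(k)_\BB$ if and only if $\sym{\alpha}{\pp}{b}=1$ for all $b\in\BB$ and all $\pp\mid\alpha$.

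For a prime $\pp$ of $K_j$, put $f(\pp)=1/g_j$ if $\pp$ splits completely in $M_j$, and $f(\pp)=0$ otherwise. Put $f(\aaa)=\prod_{\pp\mid\aaa}f(\pp)$ for simple $\aaa$, and $f(\aaa)=0$ for all other $\aaa$. Let $\mathcal R_j$ be a set of representatives for $\BB/\BB_j$ containing $0$. By orthogonality, the indicator function of the condition at $\pp$ is
\[
\frac1{|\BB|}\sum_{b\in\BB}\sym{\alpha}{\pp}{b}=f(\pp)\sum_{b\in\mathcal R_j}\sym{\alpha}{\pp}{b}.
\]

An \emph{index} is a pair $i=(j,b)$ with $j\in J$ and $b\in\mathcal R_j$; we write $b(i)=b$. Multiplying out, we find
\begin{equation}\label{eExpand}
\mathcal N=\sum_{\alpha}\Phi(\alpha/r(u))f((\alpha))\sum_{(\aaa_i)}\prod_i\sym{\alpha}{\aaa_i}{b(i)},
\end{equation}
where the inner sum is over the factorisations $(\alpha_j)=\prod_{b\in\mathcal R_j}\aaa_{(j,b)}$, $j\in J$. Lemma~\ref{lSymbol}(iii) shows that, for any $b\in\BB$, the terms of \eqref{eExpand} satisfy
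\begin{equation}\label{eShift}
\prod_i\sym{\alpha}{\aaa_i}{b(i)}=\prod_i\sym{\alpha}{\aaa_i}{b(i)-b}.
\end{equation}
We can thus remove any one variable from the denominators.

Call $(j,b)$ and $(l,b')$ \emph{linked} if $b-b'$ joins $j$ to $l$. This is a symmetric relation, and no index is linked to itself. We note the following property:
\begin{equation}\label{eLink}
\begin{array}{c}
\text{if }b,b'\in\mathcal R_j\text{ are distinct, then there is an }l\in J\text{ such that}\\
\text{every index }(l,b'')\text{ is linked to }(j,b)\text{ or to }(j,b').
\end{array}
\end{equation}
Indeed, $b-b'\notin\BB_j$, so $b-b'$ joins $j$ to some $l$. Then so does $b-b''$ or $b'-b''$.

Put $y=(\log x)^A$, with $A$ to be chosen below. For a set $I$ of indices, let $\mathcal N_I$ be the part of \eqref{eExpand} in which $\Nm\aaa_i>y$ exactly for $i\in I$. Since $\log x_j\geq(\log x)^{1/2}$, we need only consider sets $I$ that contain an index $(j,b)$ for each $j$.

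\subsection{Bilinear sums}
Suppose that $b$ joins $l$ to $j$. For a simple ideal $\mm$ of $K_l$, let $\psi_\mm$ be the character modulo $N_{E/k}\mm$ on $\OO_{K_j,S}$ obtained from $\psi_{b,\mm}$. We extend it by zero to the elements that are not coprime to the modulus.

The next lemma is proved by the method of \cite{FIMR} and \cite[Section 4]{KM}. It is important for us that only a power of $\log N$ is lost; see \cite{KR} for related estimates.

\begin{lemma}\label{lBilinear}
Let $s=3n_j$ and $2\leq M\leq N$. For complex numbers $v_\mm,w_\nn$ of absolute value at most $1$, indexed by the simple ideals of $K_l$ and $K_j$ respectively, we have
\[
\mathcal S:=\sum_{\Nm\mm\leq M}\sum_{\Nm\nn\leq N}v_\mm w_\nn\psi_\mm(\gamma(\nn))\ll M^{1-1/(4s)}N(\log N)^{s/2}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality and the multiplicativity of $\psi_\mm$, there are $v_\mm'$ with $|v_\mm'|\leq1$ such that
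\[
|\mathcal S|^s\ll M^{s-1}\Big|\sum_\beta w_\beta'\sum_\mm v_\mm'\psi_\mm(\beta)\Big|,\qquad w_\beta'=\sum_{\gamma(\nn_1)\cdots\gamma(\nn_s)=\beta}w_{\nn_1}\cdots w_{\nn_s}.
\]
By \eqref{eGenerator}, the elements $\beta$ lie in a cube $\mathcal Q\subset\OO_{K_j}$ of side $\asymp N^{3}$. The mean square estimate for the $s$-fold divisor function gives $\sum_\beta|w_\beta'|^2\ll N^s(\log N)^{s^2}$. By the Cauchy--Schwarz inequality,
\[
|\mathcal S|^{2s}\ll M^{2s-2}N^s(\log N)^{s^2}\sum_{\mm,\mm'}\Big|\sum_{\beta\in\mathcal Q}\psi_\mm(\beta)\overline{\psi_{\mm'}(\beta)}\Big|.
\]
There are $O(M^{3/2})$ pairs with $N_{E/k}\mm=N_{E/k}\mm'$, and each contributes $O(N^s)$. For any other pair, some place $v$ divides exactly one of the two norms. By Lemma~\ref{lSymbol}(ii), the character $\psi_\mm\overline{\psi_{\mm'}}$ is then non-principal. It is periodic modulo the integer $\Nm\mm\,\Nm\mm'\leq M^2$, so its sum over $\mathcal Q$ is $O(M^2N^{s-3})=O(N^s/M)$. Altogether $|\mathcal S|^{2s}\ll M^{2s-1/2}N^{2s}(\log N)^{s^2}$.
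\end{proof}

\begin{lemma}\label{lLinked}
If $A$ is large enough and $I$ contains two linked indices, then $\mathcal N_I\ll x(\log x)^{-|J|-1}$.
\end{lemma}

\begin{proof}
Write $\alpha=\varepsilon\prod_i\gamma(\aaa_i)$. By \eqref{eGenerator}, the $S$-unit $\varepsilon$ lies in a fixed compact subset of $R(k_S)$, and hence in a fixed finite set. We fix $\varepsilon$, and we restrict each $\Nm\aaa_i$ to a dyadic range. There are $(\log x)^{O(1)}$ choices of ranges, and for each of them the product of the upper endpoints is $O(x)$.

Let $i_1,i_2\in I$ be linked. Number them so that the upper endpoints $M$ for $\aaa_{i_1}$ and $N$ for $\aaa_{i_2}$ satisfy $y\leq M\leq N$. First apply \eqref{eShift} with $b=b(i_2)$. Then apply Fourier inversion on $R(k_S)$, which writes $\Phi$ as an integral of unitary characters against an integrable function. Fix one such character, and fix all variables except $\mm=\aaa_{i_1}$ and $\nn=\aaa_{i_2}$.

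The symbol with denominator $\nn$ is now trivial. Each symbol with a fixed denominator is a function of $\mm$ times a function of $\nn$, and so is the character of $R(k_S)$. The symbol with denominator $\mm$ is a function of $\mm$ times $\psi_{b(i_1)-b(i_2),\mm}(\gamma(\nn))$. The only other dependence between $\mm$ and $\nn$ is the condition that $N_{E/k}\mm$ and $N_{E/k}\nn$ be coprime. This condition is built into the definition of $\psi_\mm$.

Lemma~\ref{lBilinear} therefore applies. Summing trivially over the fixed variables, we get $\mathcal N_I\ll xy^{-\delta}(\log x)^{c_1}$, where $\delta>0$ and $c_1$ do not depend on $A$.
\end{proof}

From now on $A$ is fixed as in Lemma~\ref{lLinked}.

\subsection{Small moduli}
Suppose that $I$ contains no linked pair. By \eqref{eLink}, it contains exactly one index $(j,b_j)$ for each $j$. By \eqref{eLink} again, every index outside $I$ is linked to an index in $I$.

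\begin{lemma}\label{lSmall}
The terms of $\mathcal N_I$ with $\aaa_i\neq(1)$ for some $i\notin I$ contribute $O(x(\log x)^{-|J|-1})$.
\end{lemma}

\begin{proof}
Fix the ideals $\aaa_i$ for $i\notin I$. There are $y^{O(1)}$ choices, so it suffices to save an arbitrary power of $\log x$ for each. Choose $i_0\notin I$ with $\aaa_{i_0}\neq(1)$, and choose $j$ such that $(j,b_j)$ is linked to $i_0$. Fix also the $\alpha_l$ with $l\neq j$, which can be done in $O(x/x_j)$ ways. Only $\alpha_j$ remains to be summed.

Write $(\alpha_j)=\ccc\pp$, where $\pp$ is a prime factor of largest norm and ties are broken in a fixed way. Put $Z=\exp((\log x)^{1/4})$. By Rankin's trick, the number of $\alpha_j$ with $\Nm\pp\leq Z$ is
\[
\ll x_j\exp(-\log x_j/\log Z)(\log Z)^{O(1)}\ll x_j\exp(-\tfrac12(\log x)^{1/4}),
\]
which is acceptable. In the other terms $\Nm\pp>Z>y$, so $\pp$ divides $\aaa_{(j,b_j)}$. Fix $\ccc$ with $f(\ccc)\neq0$, write $\alpha_j=\gamma(\ccc)\varpi$, and put $Y=x_j/\Nm\ccc\gg Z$.

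Apply \eqref{eShift} with $b=b_j$. The symbol with index $(j,b_j)$ disappears. The symbols with the other indices in $I$ do not depend on $\varpi$, by Lemma~\ref{lSymbol}(ii) and the absence of links in $I$. The remaining symbols give a constant times
\[
\xi(\varpi)=\prod_{i\notin I}\psi_{b(i)-b_j,\aaa_i}(\varpi).
\]
This is a character whose modulus has norm $y^{O(1)}\leq(\log Y)^{O(1)}$. The ideals $N_{E/k}\aaa_i$ are pairwise coprime, and the factor with $i=i_0$ is non-principal. Hence $\xi$ is non-principal.

On the support of $\Phi$, the prime $\pp$ splits in $M_j$ automatically, because $\ccc\pp$ and $\ccc$ have trivial Artin symbol. The condition that $(\alpha)$ be simple, and the rule for ties, affect only $O(Y^{1/2}+\log x)$ primes $\pp$. Up to these, the sum over $\varpi$ is a bounded multiple of the sum in Lemma~\ref{lPrimes}(i). It is therefore $O(Y(\log x)^{-A'})$ for every $A'$. Summing over $\ccc$ costs a further factor $O(\log x)$.
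\end{proof}

\subsection{The main term}
We are left with the terms of $\mathcal N_I$ in which $\aaa_{(j,b_j)}=(\alpha_j)$ for every $j$. In these terms the product of the symbols is
\begin{equation}\label{eMain}
\prod_j\sym{\alpha_j}{(\alpha_j)}{b_j}\prod_{\{j,l\},\,j\neq l}\psi_{b_j,(\alpha_j)}(\alpha_l)\,\psi_{b_l,(\alpha_l)}(\alpha_j).
\end{equation}
The elements $\alpha_j$ and $\alpha_j\alpha_l$ of $E^\times$ lie in $r(u')\UU$ for suitable $u'$. Lemma~\ref{lSymbol}(iii) therefore applies to them. It shows that the first product in \eqref{eMain} is $1$. Applied to $\alpha_j$, $\alpha_l$ and $\alpha_j\alpha_l$ with the class $b_l$, it also shows that
\[
\psi_{b_l,(\alpha_j)}(\alpha_l)\,\psi_{b_l,(\alpha_l)}(\alpha_j)=1.
\]
Since $(j,b_j)$ and $(l,b_l)$ are not linked, we have $\psi_{b_l,(\alpha_j)}(\alpha_l)=\psi_{b_j,(\alpha_j)}(\alpha_l)$. So \eqref{eMain} equals $1$.

Let $h$ be the number of sets $I$ that contain one index for each $j$ and no linked pair. The set $\{(j,0):j\in J\}$ is one of them, so $h\geq1$. Lemmas~\ref{lLinked} and~\ref{lSmall} now give
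\begin{equation}\label{eFinal}
\mathcal N=h\mathcal M+O\big(x(\log x)^{-|J|-1}\big),\qquad \mathcal M=\sum_\alpha\Phi(\alpha/r(u))f((\alpha)).
\end{equation}

It remains to bound $\mathcal M$ from below. Put $\eta=1/(8|J|)$. Let $\mathcal P$ consist of the simple primes of $K_j$ of norm at most $x_j^\eta$, for all $j\in J$. Let $\ccc=\prod_j\ccc_j$ run over the simple ideals composed of primes in $\mathcal P$. Mertens' theorem for $M_j$ gives
\[
\sum_\ccc\frac{f(\ccc)}{\Nm\ccc}=\prod_v\Big(1+\sum_{\pp\in\mathcal P,\ \pp\mid v}\frac{f(\pp)}{\Nm\pp}\Big)\asymp\prod_j(\log x_j)^{1/d_j}.
\]
Normalise the terms of this sum to form a probability measure. A given prime $\pp$ divides $\ccc$ with probability at most $1/\Nm\pp$, so the mean of $\log\Nm\ccc_j$ is at most $\eta\log x_j+O(1)$. By Markov's inequality, at least half of the mass lies on ideals with $\Nm\ccc_j\leq x_j^{1/3}$ for all $j$.

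For such an ideal with $f(\ccc)\neq0$, take $\alpha_j=\gamma(\ccc_j)\varpi_j$, choosing the prime elements $\varpi_j$ one after another. By Lemma~\ref{lPrimes}(ii), the choices of $\varpi_j$, weighted by $\Phi_j(\alpha_j/r_j(u_j))$, have total weight $\gg x_j/(\Nm\ccc_j\log x_j)$. Keeping $(\alpha)$ simple excludes only $O((x_j/\Nm\ccc_j)^{1/2}+\log x)$ of them. As before, $(\varpi_j)$ splits in $M_j$, so $f((\alpha))=f(\ccc)\prod_jg_j^{-1}$. Distinct choices give distinct $\alpha$, since $(\varpi_j)$ is the largest prime factor of $(\alpha_j)$. We conclude that
\[
\mathcal M\gg\prod_jx_j(\log x_j)^{1/d_j-1}.
\]
This exceeds the error term in \eqref{eFinal} by a factor $\gg\log x$. Proposition~\ref{pLower} follows, and with it Theorem~\ref{tMain}.

\section{Anticanonical heights}
\begin{proof}[Proof of Theorem~\ref{tAnti}]
The anticanonical class is $\sum_jD_j$. Hence $\theta=1$, and $P$ is the whole slice $\sum_ju_j=1$ of $C$. It has dimension $\rho-1$, and $J(P)=J$, so $a(P)=\rho-1-\Delta$. This gives the lower bound. The matching upper bound holds exactly when $a=a(P)$ and $\nu=0$, that is, when $a(F)<a(P)$ for all proper faces $F$.

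If $T$ is anisotropic, then all $\overline e_j$ vanish and $P$ is the standard simplex. In that case $a(F)=\sum_{j\in J(F)}d_j^{-1}-1$, which increases strictly with $F$. Finally, the residues of algebraic classes are constant by Lemma~\ref{lCover}(i). A non-zero constant class vanishes at no rational point, so $\Omega$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tSerre}]
Choose $t_0\in U(k)_\BB$. Add hyperplanes defined over $k$ and missing $t_0$, until there are $n+1$ independent ones. Scale their equations to take the value $1$ on a fixed rational lift of $t_0$. The Galois group then permutes these linear forms, and they identify $k^{n+1}$ with an \'etale algebra $E$. The complement of the hyperplanes is the torus $T=(\mathrm{Res}_{E/k}\Gm)/\Gm$, with identity $t_0$.

As $\rho=1$, the polytope $P$ is a point. So $a=-\Delta$ and $\nu=0$. The thin set $\Omega\cup(U\setminus T)(k)$ has $O(B^{1-\delta})$ points of height at most $B$, for some $\delta>0$; see \cite[Section 13.1]{MW}. Theorem~\ref{tMain} now gives the result.
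\end{proof}

We end with some examples. Let $E/k$ be a cubic extension. The conics $\mathrm{Tr}_{E/k}(tx^2)=0$ define a Brauer class of order two on the complement of the irreducible curve $N_{E/k}(t)=0$ in $\PP(E)$. Over $\overline k$ they become $t_1x_1^2+t_2x_2^2+t_3x_3^2=0$, whose residue along $t_1=0$ is the non-trivial class of $-t_2/t_3$. So the class is transcendental and $\Delta=1/2$. If $t$ has trace zero, then $x=1$ is a solution. Theorem~\ref{tSerre} therefore gives the order $B(\log B)^{-1/2}$ stated in the introduction.

Next let $X=\PP^1\times\PP^1$, and let $\BB$ be generated by $(-t_1,-t_2)$. This class controls the quadrics studied in \cite{BLS, Wilson}. Our set $\Omega$ is where $-t_1$ or $-t_2$ is a square, which is the set removed by Wilson. All four $\Delta_j$ equal $1/2$, and $P$ is a segment. The segment and both of its endpoints have $a(F)=-1$. Thus $\nu=1$, and we recover Wilson's order $B\log\log B/\log B$, now over any number field.

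Finally, let $X=(\PP^1)^m$ with $m\geq2$, and let $\BB$ be generated by the cyclic algebra $(\chi,t_1\cdots t_m)$, where $\chi\in H^1(k)$ has order $d>1$. Then $\Omega$ is empty, $P$ is a simplex, and a face with $i$ vertices has $a(F)=i(2/d-1)-1$. For $d=2$ all faces have the same value, and
\[
N(B)\asymp\frac{B(\log\log B)^{m-1}}{\log B}.
\]
So every power of $\log\log B$ occurs. For $d\geq3$ the vertices dominate, and $N(B)\asymp B(\log B)^{2/d-2}$. This exceeds \eqref{eConj} by a positive power of $\log B$.

\end{document}
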